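\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\YM}{\mathrm{YM}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fG}{\mathfrak G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf The Yang-Mills energy and the positivity of\\[2mm]
holomorphic bundles on K\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $E$ be a holomorphic vector bundle over a compact K\"ahler manifold $(X,\omega)$, and let $\YM(E)$ be the limit of the energy along the Yang-Mills flow. We prove that $E$ becomes nef after twisting by $C(1+\YM(E))\,\omega$, where $C$ depends only on $(X,\omega)$ and not on the rank. For semi-stable bundles the twist is linear in the discriminant, and this order of growth is optimal. Consequently, an $L^2$ bound on the curvature gives a pointwise lower bound after a complex gauge transformation. We also bound the volume of the singular set of the flow in every codimension. The manifold $X$ need not be projective.
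\end{abstract}

\section{Introduction}

Let $E$ be a holomorphic vector bundle of rank $r$ over a compact K\"ahler manifold $(X,\omega)$ of dimension $n\geq2$. The Yang-Mills flow decreases the $L^2$ norm of the curvature within the complex gauge orbit of $E$. When $E$ is stable it leads to a Hermitian-Einstein connection \cite{Don,UY}. In general it subconverges only away from an analytic set $Z_{an}$ \cite{HT}. Bando and Siu \cite{BaS} conjectured that the limit is the double dual of the graded sheaf of the Harder-Narasimhan-Seshadri filtration. This was proved by Daskalopoulos and Wentworth for surfaces \cite{DW}, by Jacob for semi-stable bundles \cite{J2}, and by Jacob \cite{J3} and Sibley \cite{Sib} in general. Sibley and Wentworth \cite{SW} then identified $Z_{an}$ with the set where the graded sheaf is not locally free. Along the flow, the energy decreases to
\[
\YM(E)=\inf_H\int_X\Big|\frac{i}{2\pi}F_H\Big|^2\,\omega^n,
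\]
where $H$ runs over the Hermitian metrics on $E$ and endomorphisms carry the Hilbert-Schmidt norm.

These results treat one bundle at a time, and they do not say how much of $E$ is controlled by its energy. An $L^2$ bound says nothing directly about the restriction of $E$ to a given curve. Nor does it see the components of $Z_{an}$ of codimension three or more, where no energy is lost. The case $\YM(E)=0$ is understood: $E$ is then numerically flat, meaning that $E$ and $E^*$ are nef (see \cite{DPS,Simp}). Our aim is to find the form this statement takes at arbitrary energy.

For a closed real $(1,1)$-form $\delta$, write $E\langle\delta\rangle$ for $E$ formally twisted by $\delta$. We say that $E\langle\delta\rangle$ is {\em nef} if, on the bundle of lines in $E^*$, the class $c_1(\cO(1))+\delta$ is a limit of K\"ahler classes. Our main result is the following.

\begin{theorem}\label{main}
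Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq 2$. There is a constant $C=C(X,\omega)$ such that for every holomorphic vector bundle $E$ on $X$, of any rank,
\[
E\big\langle C(1+\YM(E))\,\omega\big\rangle\quad\text{is nef.}
\]
\end{theorem}

For a semi-stable bundle the energy is topological. Set
\[
\Delta(E)=\int_X\big(2r\,c_2(E)-(r-1)\,c_1(E)^2\big)\wedge\omega^{n-2}.
\]

\begin{corollary}\label{semi}
If $E$ is semi-stable of rank $r$, then $E\langle -c_1(E)/r+C(1+\Delta(E)/r)\,\omega\rangle$ is nef, with $C=C(X,\omega)$. In particular, for every holomorphic map $f:\Sigma\to X$ from a compact Riemann surface and every non-zero subbundle $G\subset f^*E$,
\[
\frac{\deg G}{\rk\, G}-\frac{\deg f^*E}{r}\leq C\Big(1+\frac{\Delta(E)}r\Big)\int_\Sigma f^*\omega .
\]
\end{corollary}

No genericity is required of the curve, and its image may be arbitrarily singular. Example \ref{sharp} shows that the linear growth cannot be improved, and that $L^2$ cannot be replaced by $L^p$ for any $p<2$.

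Theorem \ref{main} has two analytic consequences. The first says that, however much the curvature concentrates, a change of metric restores a pointwise lower bound.

\begin{theorem}\label{nakano}
Every holomorphic vector bundle $E$ of rank $r$ on $X$ has a smooth Hermitian metric $K$ with
\[
\frac i{2\pi}F_K\geq -Cr\,(1+\YM(E))\,\omega\otimes I
\]
in the sense of Nakano, where $C=C(X,\omega)$.
\end{theorem}

The second concerns the singular set of the flow. Its codimension two part is controlled by the energy identity of \cite{SW}. We control all of it.

\begin{theorem}\label{sing}
For each $p$, the irreducible components of $Z_{an}$ of codimension $p$ have total volume at most $C_r(1+\YM(E))^p$, where $C_r$ depends only on $(X,\omega)$ and $r$. If $E$ is semi-stable, the total volume is at most $C_r(1+\Delta(E))^p$.
\end{theorem}

On a projective manifold, some bound for the twist in terms of the Chern classes of a semi-stable bundle follows from Maruyama's boundedness theorem \cite{Mar}. Effective versions of boundedness were given by Elencwajg and Forster \cite{EF} and by Langer \cite{Lan}. All of these arguments proceed by induction on hyperplane sections, which a K\"ahler manifold need not have. For K\"ahler surfaces, Zhou \cite{Zh} recently proved the boundedness of semi-stable sheaves. He controls the curvature from below by plurisubharmonic weights built from the bubble tree, a method specific to real dimension four. We have not found in the literature a bound like that of Theorem \ref{main} for non-projective manifolds of dimension at least three.

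We now outline the proof. At the smallest twist that makes the dual bundle nef, the theorem of Demailly and P\u aun \cite{DP} gives a subvariety of the projectivized bundle on which the twisted class has zero volume. Resolving it, we obtain a map $f:Y\to X$ and a line subbundle $S\subset f^*E$ of large degree. The classical way to bound such a degree, due to Bogomolov \cite{Bog} and developed by Langer \cite{Lan}, is to make an elementary modification along a divisor and apply the Bogomolov inequality. Paoletti \cite{Pao} reached curves in threefolds by blowing them up first. The resulting estimates depend on the Seshadri constant of the subvariety, and we have no control of that constant.

Instead, we blow up the {\em graph} of $f$ in $Y\times X$. The graph is a pull-back of the diagonal of $X\times X$, so the only Seshadri constant that enters is that of the diagonal. (The diagonal is also blown up in \cite{DP}, for a different purpose.) The price is that the pull-back of $E$ becomes unstable on the blow-up. The main estimate shows that its instability is only of order $\YM(E)^{1/2}$, uniformly in $Y$ and $f$. This is exactly the size that the Bogomolov inequality can absorb.

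Two limitations should be noted. Our proof uses that $E$ is locally free. Also, the metric $K$ of Theorem \ref{nakano} is not the one produced by the flow, and we prove no pointwise bound for the latter.

Section \ref{bkg} fixes notation and recalls the Chern-Weil and Bogomolov inequalities. Section \ref{inst} estimates the instability of $E$ on the blow-up of a point and then on the blow-up of a graph. Theorem \ref{main} is proved in Section \ref{pf}, and Theorems \ref{nakano} and \ref{sing} in Section \ref{app}.

\section{Background}\label{bkg}

All manifolds are connected. We use the same symbol for a closed form and its cohomology class, and we omit pull-backs when they are clear. For sums of real $(p,p)$-forms, $a\leq b$ means that each homogeneous component of $b-a$ is strongly positive. This relation is preserved by holomorphic pull-back and by wedging with strongly positive forms. Since $\omega^p$ lies in the interior of the strongly positive cone, every real $(p,p)$-form $a$ on $X$ satisfies
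\begin{equation}\label{cone}
-C|a|\,\omega^p\leq a\leq C|a|\,\omega^p,\qquad C=C(n).
\end{equation}
We write $e^L=\sum_j L^j/j!$. Integrating against $e^L$ rather than a power of $L$ will keep our constants independent of the dimension of $Y$.

It is convenient to work with twisted sheaves throughout. The Chern character of $V\langle\delta\rangle$ is $\ch(V)e^\delta$. Subsheaves, quotients and pull-backs inherit the twist, and the dual is twisted by $-\delta$. Twisting changes neither stability nor the Harder-Narasimhan filtration. The curvature of a metric $H$ on a twisted bundle is
\[
R_H=\frac i{2\pi}F_H+\delta\otimes I,
\]
and the energy of a twisted bundle on $X$ is $\inf_H\int_X|R_H|^2\omega^n$. From now on any sheaf may be twisted, and $c_1$, $\ch$ and $\YM$ denote the twisted quantities. {\em We prove Theorems \ref{main}--\ref{sing} in this generality}, with $R_K$ in place of $\frac i{2\pi}F_K$.

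\medskip

Let $Z$ be a compact manifold of dimension $m\geq2$ with a K\"ahler class $L$, and let $V$ be a holomorphic vector bundle on $Z$. Set
\[
\deg_L G=\int_Z c_1(G)\,e^L,\qquad \vol(L)=\int_Ze^L .
\]
If $Q_i$ are the Harder-Narasimhan quotients of $V$, and $r_i$ their ranks, we measure the instability of $V$ by
\[
\|V\|_L^2=\sum_i\frac{(\deg_LQ_i)^2}{r_i}.
\]

\begin{definition}
{\rm A {\em weighted filtration} $\fF$ of $V$ consists of saturated subsheaves $0=G_0\subsetneq G_1\subsetneq\cdots\subsetneq G_l=V$ and real numbers $w_1>\cdots>w_l$. We set}
\begin{gather*}
c_1(\fF)=\sum_i w_i\,c_1(G_i/G_{i-1})=w_l\,c_1(V)+\sum_{i<l}(w_i-w_{i+1})\,c_1(G_i),\\
|\fF|^2=\sum_iw_i^2\,\rk(G_i/G_{i-1}),\qquad \deg_L\fF=\int_Zc_1(\fF)\,e^L.
\end{gather*}
\end{definition}

\begin{lemma}\label{HN}
$\|V\|_L$ is the smallest constant $h\geq0$ such that $\deg_L\fF\leq h\,|\fF|$ for all weighted filtrations $\fF$ of $V$.
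\end{lemma}

\begin{proof}
List the Harder-Narasimhan slopes $\mu_{(a)}$ and the weights $w_{(a)}$ in decreasing order, each repeated according to rank. A subsheaf of rank $j$ has degree at most $\mu_{(1)}+\cdots+\mu_{(j)}$. Summation by parts gives $\deg_L\fF\leq\sum_a w_{(a)}\mu_{(a)}\leq|\fF|\,\|V\|_L$. For the Harder-Narasimhan filtration, weighted by its slopes, $\deg_L\fF=|\fF|^2=\|V\|_L^2$.
\end{proof}

A saturated subsheaf $G\subset V$ of rank $j$ determines a map $\sigma_G:\det G\to\Lambda^jV$. It vanishes in codimension at least two, exactly where $G$ fails to be a subbundle. Given a metric $H$, let $\pi_i$ be the orthogonal projection onto $G_i$, and put
\[
\Psi=w_lI+\sum_{i<l}(w_i-w_{i+1})\,\pi_i .
\]
This endomorphism is defined almost everywhere, and $|\Psi|=|\fF|$.

\begin{lemma}[Chern-Weil inequality]\label{CW}
If $\gamma\geq0$ is a smooth closed $(m-1,m-1)$-form, then
\[
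\int_Zc_1(\fF)\wedge\gamma\leq\int_Z\tr(\Psi R_H)\wedge\gamma .
\]
\end{lemma}

\begin{proof}
Choose a smooth metric on $\det G_i$, with twisted curvature $\theta_i$. The function $\varphi=\log|\sigma_{G_i}|^2$ is quasi-plurisubharmonic. Where $G_i$ is a subbundle, the Gauss equation gives
\[
\frac i{2\pi}\partial\bar\partial\varphi\geq\theta_i-\tr(\pi_iR_H).
\]
The singular part of the left side is positive, so this holds on $Z$ in the sense of currents. Pairing with $\gamma$ gives $\int c_1(G_i)\wedge\gamma\leq\int\tr(\pi_iR_H)\wedge\gamma$, with equality for $i=l$. Now sum over $i$ with the coefficients appearing in $\Psi$.
\end{proof}

Next we recall the Bogomolov inequality. If $Q$ is torsion free and semi-stable with respect to $L$, then
\begin{equation}\label{bog0}
2\int_Z\ch_2(Q)\,e^L\leq\frac1{\rk\, Q}\int_Zc_1(Q)^2e^L .
\end{equation}
For stable reflexive sheaves on compact K\"ahler manifolds this is due to Bando and Siu \cite{BaS}. The general case follows in the usual way, by passing to the double duals of the Seshadri quotients and using the Hodge index theorem. The inequality is unchanged by twisting. In our normalization the Hodge index theorem gives
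\begin{equation}\label{hodge}
\int_Z c^2e^L\leq\frac1{\vol(L)}\Big(\int_Zc\,e^L\Big)^2\qquad\text{for } c\in H^{1,1}(Z,\mathbb R).
\end{equation}
Adding \eqref{bog0} over the Harder-Narasimhan quotients, we obtain for every $V$
\begin{equation}\label{bog}
2\int_Z\ch_2(V)\,e^L\leq\sum_i\frac1{r_i}\int_Zc_1(Q_i)^2e^L\leq\frac{\|V\|_L^2}{\vol(L)} .
\end{equation}

We also need to compare filtrations on $Z$ and on a blow-up. Let $\pi:\tilde Z\to Z$ be the blow-up of a submanifold $\Gamma$ of codimension at least two, with exceptional divisor $D$. Weighted filtrations $\fF$ of $V$ correspond bijectively to weighted filtrations $\tilde\fF$ of $\pi^*V$, the two agreeing off $\Gamma$. Dividing $\pi^*\sigma_{G_i}$ by its divisorial zeros shows that
\begin{equation}\label{mult}
\begin{split}
c_1(\tilde\fF)&=\pi^*c_1(\fF)+\mult_\Gamma(\fF)\,D,\\
\mult_\Gamma(\fF)&:=\sum_{i<l}(w_i-w_{i+1})\,\mathrm{ord}_\Gamma(\sigma_{G_i})\geq0 .
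\end{split}
\end{equation}

Finally, we state the theorem of Demailly and P\u aun \cite{DP} in the form we use: {\em if a nef class $\alpha$ on a compact K\"ahler manifold is not K\"ahler, then $\int_W\alpha^k=0$ for some irreducible analytic subset $W$ of dimension $k\geq1$.}

\section{Instability on blow-ups}\label{inst}

Fix a bundle $E$ on $X$ and set $M=1+\YM(E)$. Choose a metric whose curvature $R$ satisfies $\int_X|R|^2\omega^n\leq M$. The letter $C$ denotes positive constants that depend only on $(X,\omega)$ and may change from line to line. By Lemma \ref{CW} and the Cauchy-Schwarz inequality,
\begin{equation}\label{degX}
\deg_\omega\fF\leq C\sqrt M\,|\fF|
\end{equation}
for all weighted filtrations of $E$. Since $|\tr(R\wedge R)|\leq C|R|^2$, inequality \eqref{cone} gives
\begin{equation}\label{ch2}
-C|R|^2\omega^2\leq\tr(R\wedge R)\leq C|R|^2\omega^2 .
\end{equation}

Let $b:B\to X\times X$ be the blow-up of the diagonal, with exceptional divisor $D$, and let $p,q:B\to X$ be the two projections. For all small $\eps>0$ the class
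\[
L_\eps=p^*\omega+q^*\omega-\eps D
\]
is K\"ahler. The fiber of $p$ over $x$ is the blow-up $X_x$ of $X$ at $x$. Hence $\omega-\eps D$ is K\"ahler on $X_x$, for a range of $\eps$ independent of $x$. We write $\hat\eps=\eps^{n-1}/(n-1)!$.

Our first estimate bounds the order to which a filtration can degenerate at a point.

\begin{proposition}\label{point}
There are constants $c_0>0$ and $C$, depending only on $(X,\omega)$, such that
\[
\deg_\omega\fF+c_0\,\mult_x(\fF)\leq C\sqrt M\,|\fF|
\]
for every $x\in X$ and every weighted filtration $\fF$ of $E$.
\end{proposition}

\begin{proof}
Work on $X_x$ with the class $L=\omega-\eps D$. Here $D^n=(-1)^{n-1}$, and $D$ annihilates all classes of positive degree pulled back from $X$. So for $g\in H^{1,1}(X,\mathbb R)$ and $\nu\in\mathbb R$,
\begin{equation}\label{num}
\begin{split}
\int(g+\nu D)\,e^L&=\int_Xg\,e^\omega+\hat\eps\,\nu,\\
\int(g+\nu D)^2e^L&=\int_Xg^2e^\omega-\frac{\eps^{n-2}}{(n-2)!}\,\nu^2 .
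\end{split}
\end{equation}
Let $h=\|E\|_L$, computed on $X_x$. By \eqref{mult}, \eqref{num} and Lemma \ref{HN}, it suffices to prove $h\leq C\sqrt M$ for one small $\eps$ depending only on $(X,\omega)$. We can then take $c_0=\hat\eps$. Until $\eps$ is fixed at the end of the proof, the constants are independent of it.

Let $Q_i$ be the Harder-Narasimhan quotients of $E$ on $X_x$, with ranks $r_i$ and slopes $\mu_i$. Write $c_1(Q_i)=g_i+\nu_iD$, and put
\[
d_i=\int_Xg_i\,e^\omega,\qquad a^2=\sum_i\frac{\nu_i^2}{r_i}.
\]
Then $r_i\mu_i=d_i+\hat\eps\nu_i$, and therefore $(\sum_i d_i^2/r_i)^{1/2}\leq h+\hat\eps a$. By \eqref{ch2},
\[
\int\ch_2(E)\,e^L=\int_X\ch_2(E)\,e^\omega\geq-CM .
\]
Combining this with the first inequality of \eqref{bog}, with \eqref{num}, and with \eqref{hodge} on $X$, we find
\[
\eps^{n-2}a^2\leq C\Big(M+\sum_i\frac{d_i^2}{r_i}\Big)\leq C\big(M+h^2+\eps^{2n-2}a^2\big).
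\]
For small $\eps$ the last term can be absorbed on the left, which leaves
\begin{equation}\label{a}
\hat\eps\,a\leq C\eps^{n/2}\big(\sqrt M+h\big).
\end{equation}

The Harder-Narasimhan filtration, weighted by the $\mu_i$, corresponds to a weighted filtration $\fF$ of $E$ on $X$. It has $|\fF|=h$ and $\deg_\omega\fF=\sum_i\mu_id_i$. Using \eqref{degX}, the Cauchy-Schwarz inequality and \eqref{a}, we get
\[
h^2=\sum_i\mu_id_i+\hat\eps\sum_i\mu_i\nu_i\leq C\sqrt M\,h+C\eps^{n/2}\big(\sqrt M+h\big)h .
\]
Now fix $\eps$ so small that $C\eps^{n/2}\leq1/2$. Then $h\leq C\sqrt M$.
\end{proof}

We turn to graphs. Two classes built from $B$ will be needed. Let $\Omega$ be the product K\"ahler form on $X\times X$. Since $b_*(D^j)=0$ for $0<j<n$,
\[
\eta:=b_*\big(e^{L_\eps}\big)=e^\Omega+O(\eps^n).
\]
The divisor $D$ is the projectivized tangent bundle of $X$. On it $p=q$, and $-D$ restricts to the hyperplane class of each fiber. Hence
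\[
\chi:=\hat\eps^{-1}\,p_*\big(D\,e^{L_\eps}\big)=e^{2\omega}+O(\eps).
\]
In both formulas the error is a polynomial in $\eps$ whose coefficients are sums of real $(j,j)$-classes. By \eqref{cone} we can fix $\eps$, depending only on $(X,\omega)$, so that $L_\eps$ is K\"ahler and $\eta$ and $\chi$ have closed representatives with
\begin{equation}\label{choice}
\tfrac12e^\Omega\leq\eta\leq2e^\Omega,\qquad \tfrac12e^{2\omega}\leq\chi\leq2e^{2\omega},\qquad 4\cdot3^n\,\hat\eps\leq c_0 .
\end{equation}
From now on $C$ may depend on this $\eps$.

Let $Y$ be any compact K\"ahler manifold, of dimension $k\geq1$, and let $f:Y\to X$ be any holomorphic map. Put $u=f^*\omega$, choose a K\"ahler form $\alpha$ on $Y$, and set
\[
\beta=\alpha+u,\qquad A=\int_Ye^\beta .
\]
Since $u^{n+1}=0$, the function $\lambda\mapsto\int_Ye^{\alpha+\lambda u}$ is a polynomial of degree at most $n$, with non-negative coefficients. Thus
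\begin{equation}\label{poly}
A\leq\int_Ye^{\beta+u}\leq\int_Ye^{\beta+2u}\leq3^nA .
\end{equation}

Let $\pi:Z\to Y\times X$ be the blow-up of the graph $\Gamma$ of $f$. Then $Z\to Y$ is the pull-back by $f$ of the fiber bundle $p:B\to X$. We keep the letters $D$ and $q$ for the exceptional divisor of $Z$ and its projection to the factor $X$. Since $Z$ is a submanifold of $Y\times B$, the class
\[
L=\beta+L_\eps
\]
is K\"ahler on $Z$. The map $f\times\mathrm{id}$ is transverse to the diagonal, with preimage $\Gamma$, so the direct images defining $\eta$ and $\chi$ commute with pull-back. For classes $c$ on $Y\times X$ and $c'$ on $Y$ this gives
\begin{equation}\label{push}
\int_Z\pi^*c\;e^L=\int_{Y\times X}c\,e^\beta\,\eta,\qquad \int_Zc'\,D\,e^L=\hat\eps\int_Yc'\,e^\beta\,f^*\chi .
\end{equation}
Write $v$ for the pull-back of $\omega$ from the second factor of $Y\times X$. On $Y\times X$ we have $\frac12e^{u+v}\leq\eta\leq2e^{u+v}$.

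\begin{lemma}\label{sizes}
With constants independent of $Y$, $f$, $\alpha$ and $E$,
\begin{gather*}
\vol(L)\geq A/C,\qquad 0\leq\int_ZD\,e^L\leq\tfrac12c_0A,\\
\Big|\int_ZD^2e^L\Big|\leq CA,\qquad\Big|\int_Z\ch_2(q^*E)\,e^L\Big|\leq CMA .
\end{gather*}
\end{lemma}

\begin{proof}
The first two estimates follow from \eqref{push}, \eqref{choice} and \eqref{poly}. For the third, note that
\[
\int_ZD^2e^L=\int_Ye^\beta f^*p_*\big(D^2e^{L_\eps}\big).
\]
The fixed class $p_*(D^2e^{L_\eps})$ has a representative lying between $\pm Ce^{2\omega}$, so \eqref{poly} applies. Finally, by \eqref{push} and \eqref{ch2}, the last quantity is at most
\[
C\int_{Y\times X}|R|^2v^2\wedge e^{\beta+u+v}\leq C\int_Ye^{\beta+u}\int_X|R|^2\omega^n\leq CMA .\qedhere
\]
\end{proof}

The following is our main estimate. Its proof separates the part of the degree that is visible on $Y\times X$ from the part carried by the exceptional divisor.

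\begin{proposition}\label{graph}
We have $\|q^*E\|_L\leq C\sqrt M\,A$, where $C$ depends only on $(X,\omega)$.
\end{proposition}

\begin{proof}
Let $\tilde\fG$ be a weighted filtration of $q^*E$ on $Z$, and let $\fG$ be the corresponding filtration on $Y\times X$. Put $\nu=\mult_\Gamma(\fG)\geq0$. Let $\gamma$ be the component of $e^\beta\wedge\eta$ of bidegree $(n+k-1,n+k-1)$. By \eqref{mult}, \eqref{push} and Lemma \ref{sizes},
\begin{equation}\label{split}
\deg_L\tilde\fG\leq\int_{Y\times X}c_1(\fG)\wedge\gamma+\tfrac12c_0A\,\nu .
\end{equation}

We first restrict $\fG$ to a general fiber $\{y\}\times X$. Each $\sigma_{G_i}$ restricts to a generically decomposable section that still vanishes in codimension at least two. Its order at $f(y)$ equals $\mathrm{ord}_\Gamma(\sigma_{G_i})$. To see this, use local coordinates $(y,z)$ in which $\Gamma=\{z=0\}$, and expand in $z$. So $\fG$ restricts to a weighted filtration $\fG_y$ of $E$ with
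\[
|\fG_y|=|\fG|,\qquad c_1(\fG_y)=c_1(\fG)|_{\{y\}\times X},\qquad\mult_{f(y)}(\fG_y)=\nu .
\]

Now let
\[
\gamma_0=\frac12\,\frac{\beta^k}{k!}\wedge\frac{v^{n-1}}{(n-1)!}.
\]
Since $\eta\geq\frac12e^{u+v}$, we have $\gamma\geq\gamma_0$. The class of $\beta^k/k!$ is $A$ times the class of a point of $Y$, so
\[
\int c_1(\fG)\wedge\gamma_0=\tfrac12A\,\deg_\omega\fG_y .
\]
To the closed form $\gamma-\gamma_0\geq0$ we apply Lemma \ref{CW}, using the metric pulled back from $X$. At each point, $\tr(\Psi R)$ is the pull-back of a $(1,1)$-form on $X$ of norm at most $|\fG|\,|R|$. Hence $\tr(\Psi R)\leq C|\fG|\,|R|\,v$, and
\begin{align*}
\int c_1(\fG)\wedge(\gamma-\gamma_0)&\leq C|\fG|\int_{Y\times X}|R|\,v\wedge e^{\beta+u+v}\\
&\leq C|\fG|\int_Ye^{\beta+u}\int_X|R|\,\omega^n\leq C\sqrt M\,A\,|\fG| .
\end{align*}
Substituting both terms into \eqref{split} gives
\[
\deg_L\tilde\fG\leq C\sqrt M\,A\,|\fG|+\tfrac12A\Big(\deg_\omega\fG_y+c_0\,\mult_{f(y)}(\fG_y)\Big).
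\]
By Proposition \ref{point}, the right side is at most $C\sqrt M\,A\,|\fG|$. The result follows from Lemma \ref{HN}.
\end{proof}

\section{Proof of the main theorem}\label{pf}

We keep the notation of Section \ref{inst}. An elementary modification along $D$ turns Proposition \ref{graph} into a bound for line subbundles of $f^*E$.

\begin{proposition}\label{key}
Let $f:Y\to X$ be a holomorphic map from a compact K\"ahler manifold of positive dimension, and let $S\subset f^*E$ be a line subbundle. Let $\alpha$ be a nef class on $Y$ and put $\beta=\alpha+f^*\omega$. Then
\[
\int_Yc_1(S)\,e^\beta\,f^*\chi\leq CM\int_Ye^\beta,
\]
where $C$ depends only on $(X,\omega)$.
\end{proposition}

\begin{proof}
Both sides are continuous in $\alpha$, so we may assume that $\alpha$ is K\"ahler. On $D$ the map $q$ agrees with the composition $D\to Y\to X$. Thus $S$ defines a line subbundle of $q^*E|_D$.

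Let $V$ be the sheaf of meromorphic sections of $q^*E$ with at most a simple pole along $D$ and with polar part in $S$. If $z$ is a local equation of $D$, and $e_1,\dots,e_r$ is a local frame with $e_1$ spanning $S$ along $D$, then $V$ has the frame $e_1/z,e_2,\dots,e_r$. So $V$ is locally free, and there is an exact sequence
\[
0\longrightarrow q^*E\longrightarrow V\longrightarrow S(D)|_D\longrightarrow0 .
\]
It follows that
\begin{equation}\label{chV}
\ch_2(V)=\ch_2(q^*E)+c_1(S)\,D+\tfrac12D^2 .
\end{equation}

We claim that $\|V\|_L\leq C\sqrt M\,A$. Let $\fG'=(G_i',w_i)$ be a weighted filtration of $V$. The sheaves $G_i=G_i'\cap q^*E$, with the same weights, form a weighted filtration $\fG$ of $q^*E$. The quotients $G_i'/G_i$ are an increasing sequence of subsheaves of a line bundle on the irreducible divisor $D$, and the last one is the whole line bundle. Let $j$ be the first index for which this quotient is non-zero. Then
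\[
c_1(\fG')=c_1(\fG)+w_jD,\qquad |w_j|\leq|\fG|=|\fG'| .
\]
By Lemma \ref{HN}, Proposition \ref{graph} and Lemma \ref{sizes},
\[
\|V\|_L\leq\|q^*E\|_L+\int_ZD\,e^L\leq C\sqrt M\,A,
\]
which proves the claim.

Now apply \eqref{bog} to $V$. Since $\vol(L)\geq A/C$, we get $\int_Z\ch_2(V)\,e^L\leq CMA$. By \eqref{chV} and Lemma \ref{sizes}, this implies
\[
\int_Zc_1(S)\,D\,e^L\leq CMA .
\]
By \eqref{push}, the left side equals $\hat\eps\int_Yc_1(S)\,e^\beta f^*\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\YM(E^*)=\YM(E)$, it is enough to prove the statement for $E^*$. Let $P\to X$ be the bundle of lines in $E$, and let $S$ be the tautological subbundle. Then $E^*\langle t\omega\rangle$ is nef exactly when $t\omega-c_1(S)$ is nef on $P$. This class is K\"ahler for large $t$. Let $N$ be the least $t\geq0$ for which it is nef. We must show that $N\leq CM$, and we may assume $N>0$.

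The class
\[
\alpha_0=N\omega-c_1(S)
\]
is nef. It is not K\"ahler, since the K\"ahler cone is open and $N$ is minimal. By convexity, $\alpha_0+t\omega$ is K\"ahler for every $t>0$. The theorem of Demailly and P\u aun gives an irreducible analytic set $W\subset P$ of dimension $k\geq1$ with $\int_W\alpha_0^k=0$. Let $Y\to W$ be a resolution obtained by blowing up $P$ along smooth centers, so that $Y$ is K\"ahler. Let $f:Y\to X$ be the induced map, and let $u=f^*\omega$.

For $\tau>0$ we apply Proposition \ref{key} with $\beta=\tau\alpha_0+u$. Write
\[
A=\int_Ye^\beta=\sum_{j=0}^{\min(k,n)}a_j,\qquad a_j=\int_Y\frac{(\tau\alpha_0)^{k-j}\,u^j}{(k-j)!\,j!}\geq0 .
\]
We have $A>0$, because $\beta$ comes from a K\"ahler class on $P$. By the choice of $W$, we also have $a_0=0$. Therefore
\begin{align*}
\int_Yu\,e^{\beta+2u}&\geq\int_Yu\,e^\beta=\sum_jj\,a_j\geq A,\\
\int_Y\alpha_0\,e^{\beta+2u}&=\frac1\tau\sum_j(k-j)\,3^ja_j\leq\frac{3^nk}\tau\,A .
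\end{align*}
The classes $u$, $\alpha_0$ and $\beta$ are nef, so the bounds \eqref{choice} for $\chi$ may be multiplied by them and integrated. Since $c_1(S)=Nu-\alpha_0$, we obtain
\begin{align*}
CMA\geq\int_Yc_1(S)\,e^\beta f^*\chi&\geq\frac N2\int_Yu\,e^{\beta+2u}-2\int_Y\alpha_0\,e^{\beta+2u}\\
&\geq\Big(\frac N2-\frac{2\cdot3^nk}\tau\Big)A .
\end{align*}
Dividing by $A$ and letting $\tau\to\infty$ gives $N\leq2CM$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{semi}]
Let $E^\circ=E\langle\delta\rangle$, where $\delta$ is the harmonic representative of $-c_1(E)/r$. Then $-2\int_X\ch_2(E^\circ)\,\omega^{n-2}=\Delta(E)/r$. With the normalization $|\omega|^2=n$, every metric on $E^\circ$ satisfies the standard identity
\[
\int_X|R_H|^2\omega^n=\int_X|\Lambda R_H|^2\omega^n+n(n-1)\,\frac{\Delta(E)}r,
\]
where $\Lambda$ is contraction with $\omega$. A semi-stable bundle has an approximate Hermitian-Einstein structure \cite{J1,LZ}, so the first term on the right can be made arbitrarily small. Thus
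\begin{equation}\label{energy}
\YM(E^\circ)=n(n-1)\,\Delta(E)/r ,
\end{equation}
and the first assertion is Theorem \ref{main} for $E^\circ$.

For the second, apply the theorem to the dual of $E^\circ$ and pull back to $\Sigma$. On a curve, every quotient of a nef twisted bundle has non-negative degree \cite[\S6.4]{Laz}. Applied to the quotient $G^*$ of $f^*E^*$, this is the stated inequality.
\end{proof}

Because the constant does not depend on the rank, Theorem \ref{main} contains the classical case of zero energy. Indeed, if $\YM(E)=0$, then $\YM(E^{\otimes j})=0$ for all $j$, so $E^{\otimes j}\langle C\omega\rangle$ is nef. Restricting to lines of the form $\ell^{\otimes j}$ shows that $E\langle C\omega/j\rangle$ is nef. Hence $E$ is nef, and likewise $E^*$.

\begin{example}\label{sharp}
{\rm Let $X=\mathbb P^2$, with $\omega$ in the hyperplane class, and let $T$ be a set of $d$ points on a line $\ell$. Since $H^2(\mathbb P^2,\cO)=0$, the Serre construction gives a locally free extension
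\[
0\longrightarrow\cO\longrightarrow E\longrightarrow\cI_T\longrightarrow0 .
\]
This bundle is semi-stable, and $\YM(E)=4d$ by \eqref{energy}. Its restriction to $\ell$ has the quotient $\cO_\ell(-d)$, so $E\langle t\omega\rangle$ is nef only if $t\geq d$. Thus linear growth in the energy is optimal.

The Yang-Mills flow on $E$ subconverges off $T$ to a flat connection on $\cO\oplus\cO$, with bounded energy. By H\"older's inequality, the $L^p$ norm of the curvature tends to zero along this subsequence for each $p<2$. So no $L^p$ norm with $p<2$ bounds the twist. Pulling $E$ back to a product $\mathbb P^2\times X'$ gives the same two conclusions in every dimension.}
\end{example}

\section{Curvature bounds and the singular set}\label{app}

In this section $C_r$ denotes constants that depend only on $(X,\omega)$ and the rank $r$. As before, $M=1+\YM(E)$.

\begin{proof}[Proof of Theorem \ref{nakano}]
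We use the following theorem of Berndtsson \cite{Ber}. Let $\rho:P\to U$ be a proper holomorphic submersion with K\"ahler total space, and let $\mathcal L$ be a line bundle on $P$ with a semi-positive metric. Then the $L^2$ metric on $\rho_*(K_{P/U}\otimes\mathcal L)$ is Nakano semi-positive.

Let $\delta$ be the twist of $E$, and let $\rho:P\to X$ be the bundle of lines in $E^*$. By Theorem \ref{main}, there are $t\leq CM$ and a metric on $\cO(1)$ whose curvature form $\theta$ satisfies $\theta+\delta+t\omega>0$. For the underlying untwisted bundles,
\[
\rho_*\big(K_{P/X}\otimes\cO(r+1)\big)=E\otimes\det E .
\]
Give this bundle the $L^2$ metric $K'$. Locally on $X$ we can write $\delta+t\omega=\frac i{2\pi}\partial\bar\partial\varphi$. Apply Berndtsson's theorem to $\cO(r+1)$ with its metric multiplied by $e^{-(r+1)\varphi}$. The result is
\[
\frac i{2\pi}F_{K'}+(r+1)(\delta+t\omega)\otimes I\geq0
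\]
in the sense of Nakano.

Let $\kappa$ be the harmonic representative of the twisted class $c_1(E)$. This class is also represented by $\tr R$, so $\sup|\kappa|\leq C\sqrt{rM}$. Choose a metric on $\det E$ with curvature form $\kappa-r\delta$. Dividing $K'$ by it gives a metric $K$ on $E$ with
\[
R_K=\frac i{2\pi}F_{K'}+\big((r+1)\delta-\kappa\big)\otimes I\geq-\big((r+1)t\,\omega+\kappa\big)\otimes I\geq-CrM\,\omega\otimes I .\qedhere
\]
\end{proof}

The metric $K$ controls the Chern forms in all degrees.

\begin{corollary}
Fix a norm on $H^*(X,\mathbb R)$. Then $\|\ch_p(E)\|\leq C_r(1+\YM(E))^p$ for all $p$.
\end{corollary}

\begin{proof}
Choose $0<t\leq C_rM$ with $R_K+t\omega\otimes I\geq0$, and set $\Theta=\tr R_K+(r+1)t\omega$. This is a K\"ahler form whose class has norm at most $C_rM$. For every tangent vector $\xi$, the endomorphism $R_K(\xi,\bar\xi)$ lies between $\pm\Theta(\xi,\bar\xi)\,I$. So $R_K$ has norm at most $C_r$ with respect to $\Theta$, and by \eqref{cone}
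\[
-C_r\Theta^p\leq\tr(R_K^p)\leq C_r\Theta^p .
\]
The pairing of $\ch_p(E)$ with any fixed closed real $(n-p,n-p)$-form is therefore bounded by a multiple of $\int_X\Theta^p\omega^{n-p}\leq C_rM^p$.
\end{proof}

For Theorem \ref{sing} we need a B\'ezout inequality. The argument is that of Ein and Lazarsfeld \cite{EL}, which carries over to K\"ahler manifolds.

\begin{lemma}\label{bezout}
Let $\cI\subset\cO_X$ be a non-zero ideal sheaf that is a quotient of an untwisted Hermitian bundle with Griffiths curvature at least $-t\omega\otimes I$, where $t>0$. Then the components $W$ of codimension $p$ of the zero set of $\cI$ satisfy
\[
\sum_W\int_W\omega^{n-p}\leq t^p\int_X\omega^n .
\]
\end{lemma}

\begin{proof}
Let $\tilde X\to X$ be a resolution with $\cI\cdot\cO_{\tilde X}=\cO(-\mathcal D)$. Curvature increases in quotients, so the class $\vartheta=t\omega-\mathcal D$ contains a semi-positive form. Hence
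\[
\int(t\omega)^n\geq\int\big((t\omega)^n-\vartheta^n\big)=\sum_{j=1}^{n}\int_{\mathcal D}(t\omega)^{n-j}\vartheta^{j-1}\geq t^{n-p}\int_{\mathcal D}\omega^{n-p}\vartheta^{p-1}.
\]
Every component of $\mathcal D$ contributes a non-negative amount to the last integral. Those mapping onto $W$ together contribute $e_W\int_W\omega^{n-p}$, where $e_W$ is the degree of $(-\mathcal D)^{p-1}$ on their general fiber over $W$. This degree is the Hilbert-Samuel multiplicity of $\cI$ along $W$, so $e_W\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
Let $0=G_0\subset G_1\subset\cdots\subset G_l=E$ be a Harder-Narasimhan-Seshadri filtration, with stable quotients $Q_i$ of rank $r_i$. By \cite{SW}, $Z_{an}$ is the set where $\oplus_iQ_i$ is not locally free. This is the set where some $G_i$ is not a subbundle, so it is the union of the zero sets of the maps $\sigma_{G_i}$.

We first bound the classes $c_1(G_i)$. By the Hodge index theorem,
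\[
\mathcal Q(c)=\frac2{\vol(\omega)}\Big(\int_Xc\,e^\omega\Big)^2-\int_Xc^2e^\omega
\]
is a positive definite quadratic form on $H^{1,1}(X,\mathbb R)$. Apply \eqref{bog0} to each $Q_i$, and then use \eqref{degX}, Lemma \ref{HN} and \eqref{ch2}. This gives
\[
\sum_i\frac{\mathcal Q(c_1(Q_i))}{r_i}\leq\frac{2\|E\|_\omega^2}{\vol(\omega)}-2\int_X\ch_2(E)\,e^\omega\leq CM .
\]
So the harmonic representative of each $c_1(G_i)$ is bounded pointwise by $C_r\sqrt M$.

The ideal generated by $\sigma_{G_i}$ is a quotient of $\Lambda^{\rk\, G_i}E^*\otimes\det G_i$, and in this bundle the twists cancel. Give $E^*$ the metric of Theorem \ref{nakano}, and give $\det G_i$ a metric with harmonic twisted curvature. The Griffiths curvature of the product is then at least $-C_rM\omega\otimes I$. Lemma \ref{bezout} shows that the codimension $p$ components of the zero set of $\sigma_{G_i}$ have total volume at most $C_rM^p$. Each irreducible component of $Z_{an}$ is a component of one of these zero sets, and there are fewer than $r$ of them. This proves the first assertion.

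Twisting does not change the filtration. So for semi-stable $E$ we may apply the same argument to $E^\circ$, and \eqref{energy} gives the second assertion.
\end{proof}

\end{document}
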